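\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\Rt}{\mathsf R}
\newcommand{\pf}{\mathfrak p}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\taut}{taut}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

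\title[]{Non-tautological product cycles with many factors on the moduli space of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the class of $\Ac_{g_1}\times\dots\times\Ac_{g_l}$ in $\Ac_g$ is not tautological, for any number $l\ge2$ of factors, when $g_l\ge\max(2g/3,7)$ or when $g_l\ge\max(g/2,5)$ is odd. This holds already in cohomology, and the first $l-1$ factors may be replaced by any cycle with non-zero tautological projection. The classes are detected by a residual automorphic representation attached to a cusp form of weight $2g_l+2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Product cycles}

Let $\Ac_g$ be the moduli stack of principally polarized abelian varieties of dimension $g$. The Chern classes $\lambda_i$ of the Hodge bundle generate the tautological ring $\Rt^*(\Ac_g)\subset\CH^*(\Ac_g)$. By \cite{vdG99},
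$$
\Rt^*(\Ac_g)\cong H^*(\LG_g,\Q)/(\lambda_g)\,,
$$
where $\LG_g$ is the Grassmannian of Lagrangian subspaces of $\C^{2g}$. This ring has dimension $2^{g-1}$. We put $\Rt^*(\Ac_0)=\Q$. A class $\alpha\in\CH^*(\Ac_g)$ has a tautological projection \cite{CMOP24}, characterized on a toroidal compactification by
$$
\int_{\overline\Ac_g}\overline\alpha\cdot\Lambda\cdot\lambda_g=\int_{\overline\Ac_g}\taut(\alpha)\cdot\Lambda\cdot\lambda_g\qquad\text{for all }\Lambda\in\Rt^*(\Ac_g)\,.
$$
For classes $\alpha$ on $\Ac_k$ and $\beta$ on $\Ac_n$, we write $\alpha\times\beta$ for the pushforward of $\alpha\otimes\beta$ along the product map $\Ac_k\times\Ac_n\to\Ac_{k+n}$. The question studied here is when these classes fail to be tautological.

\subsection{Earlier results}

Canning, Oprea and Pandharipande \cite{COP} showed that $[\Ac_1\times\Ac_{g-1}]$ is not tautological for $g=6$, and predicted the same for all $g\ge8$. Iribar L\'opez \cite[Theorem 2]{IL24} proved this for $g=12$ and for even $g\ge16$, using Hecke operators. The modularity of Noether-Lefschetz cycles in cohomology \cite{GGI26,Ya26} implies that the cohomology class is tautological for $g\le5$ and $g=7$. The non-vanishing results of \cite{GGI26} concern the genera just listed.

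The proofs in \cite{COP,IL24} pull back along the Torelli map. That pullback is zero for every product locus except those of type $(1,g-1)$, $(2,g-2)$, $(1,1,g-2)$ and $(3,3)$, by \cite[Section 1.7]{CDF26}. General products therefore need a different method.

\subsection{Products with a large factor}

\begin{defn}
A pair $(k,n)$ of positive integers is \emph{admissible} if
\begin{itemize}
\item $n\ge5$ is odd and $k\le n$, or
\item $n\ge8$ is even and $k\le n/2$.
\end{itemize}
\end{defn}

\begin{thm}\label{thm: main}
Let $(k,n)$ be admissible, and let $\alpha\in\CH^*(\Ac_k)$ satisfy $\taut(\alpha)\ne0$. Then the cohomology class of $\alpha\times[\Ac_n]$ is not tautological. In particular, $\alpha\times[\Ac_n]\notin\Rt^*(\Ac_{k+n})$.
\end{thm}

\begin{cor}\label{cor: products}
Let $g=g_1+\dots+g_l$ with $l\ge2$ and all $g_i\geq 1$. Suppose that $g_l\ge\max(2g/3,7)$, or that $g_l\ge\max(g/2,5)$ is odd. Then, over any algebraically closed field,
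$$
[\Ac_{g_1}\times\dots\times\Ac_{g_l}]\notin\Rt^*(\Ac_g)\,.
$$
\end{cor}

For $k=1$ the theorem covers $g=6$ and all $g\ge8$. This contains \cite[Theorem 2]{IL24} and is optimal in cohomology. At the other end of the range, $[\Ac_1^{\,n}\times\Ac_n]$ is not tautological for any odd $n\ge5$. This locus has $g/2+1$ factors and codimension about $3g^2/8$. In genus $7$ we obtain the non-tautological class $[\Ac_1\times\Ac_1\times\Ac_5]$.

We do not obtain a complete classification. No claim is made for products outside the range of Corollary \ref{cor: products}, and we do not know whether that range is optimal in the Chow ring.

\subsection{The residue map}

Theorem \ref{thm: main} will follow from an exact formula. For $k\le n$, consider
$$
\Delta:\Ac_k\times\Ac_{n-k}\longrightarrow\Ac_k\times\Ac_n\,,\qquad(B,C)\mapsto(B,B\times C)\,.
$$

\begin{thm}\label{thm: residue}
Let $(k,n)$ be admissible, with $n\ge2k$ or $n=k$. There is a linear map
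$$
\res:H^*(\Ac_{k+n},\C)\longrightarrow\Rt^*(\Ac_k)\otimes\Rt^*(\Ac_{n-k})\otimes\C
$$
that vanishes on tautological classes and satisfies
$$
\res(\alpha\times\beta)=\Delta^*(\taut(\alpha)\otimes\beta)\qquad\text{for all }\alpha\in\CH^*(\Ac_k),\ \beta\in\Rt^*(\Ac_n)\,.
$$
\end{thm}

Let $\Rt^*_{\mathsf{pr}}(\Ac_g)$ be the span of the pushforwards of $\lambda$ monomials from all product loci \cite{COP}.

\begin{cor}\label{cor: dimension}
For $g=6$ and $g\ge8$, the space $\Rt^*_{\mathsf{pr}}(\Ac_g)/\Rt^*(\Ac_g)$ has dimension at least $2^{g-3}$.
\end{cor}

\subsection{The method and its sources}

The map $\res$ is the projection to a residual representation $\pi$ of $\Sp_{2g}$, attached to a cusp form of weight $2n+2$. Parameters of this shape appear in the calculations of intersection cohomology in \cite[Appendix]{HT18} and \cite{CPT26}. Two things have to be shown.

First, $\pi$ must have a non-zero period over $\Sp_{2k}\times\Sp_{2n}$ on a cohomological vector. Such periods of residual representations were studied for $k=n$ in \cite{GRS99,LO18}. We use the theta correspondence, a regularization by Hecke operators in the manner of \cite{KR94,Ic01}, and Schwartz forms of Kudla--Millson type \cite{KM90}.

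Second, the resulting harmonic forms must not be exact. For this we use Franke's filtration, as in \cite{Gr13}, but we separate its pieces by Hodge type instead of by degree. The restriction on Hodge types in Lemma \ref{lem: acyclic} is modelled on the boundary calculations of \cite{HZ94}.

\subsection{Plan of the paper}

Section \ref{sec: hecke} collects three local lemmas. We construct $\pi$ in Section \ref{sec: pi} and study its period in Section \ref{sec: period}. Section \ref{sec: coh} shows that enough of its classes survive in $H^*(\Ac_g)$, and Section \ref{sec: proofs} proves the results above. Except in Corollary \ref{cor: products}, the ground field is $\C$.

\section{Hecke operators}\label{sec: hecke}

\subsection{Notation}

Let $k\le n$, $g=k+n$ and $m=n-k$. Let $V=V_1\oplus V_2$ be the sum of the standard symplectic spaces of dimensions $2k$ and $2n$, and put
$$
G=\Sp(V)\,,\quad G_i=\Sp(V_i)\,,\quad H=G_1\times G_2\,,\quad K=U(g)\,,\quad K_q=G(\Z_q)\,,\quad[G]=G(\Q)\backslash G(\A)\,.
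$$
We write $\Hc_g=G(\R)/K$. Let $I_1\subset\dots\subset I_g$ be the standard isotropic flag. The stabilizer $P_r$ of $I_r$ has unipotent radical $N_r$, Levi factor $\GL_r\times\Sp_{2g-2r}$ and modulus $|\det|^{2g-r+1}$. Parabolic induction is normalized.

The Satake isomorphism identifies the spherical Hecke algebra $\mathbb T_q$ with the Weyl invariants in $\C[b_1^{\pm1},\dots,b_g^{\pm1}]$. Put
$$
D_q(X)=(X-1)\prod_{i=1}^g(X-b_i)(X-b_i^{-1})\in\mathbb T_q[X]\,.
$$
The \emph{parameter} of an unramified representation is the multiset of roots of $D_q$ on it. We abbreviate $\{q^{(d-1)/2},q^{(d-3)/2},\dots,q^{(1-d)/2}\}$ to $[d]$. In this section all groups are taken over $\Q_q$.

\subsection{Three lemmas}

\begin{lem}\label{lem: kill}
Let $q$ be odd.
\begin{enumerate}[label=\alph*)]
\item For integers $|t|\le m$, the operator $D_q(q^t)$ kills every function on $G_2\backslash G/K_q$.
\item Let $r=i+j$ with $j>i$. Let $F$ be a function on $\GL_r/\GL_r(\Z_q)$ with $F(ly)=|\det l|^{(j-i-1)/2}F(y)$ for $l\in\GL_j$. Then $(1-b_1)\cdots(1-b_r)$ kills $F$.
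\end{enumerate}
\end{lem}

\begin{proof}
The space $G/G_2$ is a closed orbit in $V^{2k}$, and $\GL_r/\GL_j$ is the closed orbit $\{AB=1\}$ in $M_{i\times r}\times M_{r\times i}$. By the unramified theta correspondence \cite{Ho79,Ra82} for $(\Sp_{2g},O(2k,2k))$ and $(\GL_r,\GL_{2i})$, a Hecke operator kills all spherical Schwartz functions on these vector spaces if it vanishes on all parameters containing $[2m+1]$, respectively $[j-i]$. It then kills all spherical functions on the orbits, since a Hecke operator is a finite sum. This proves a). For b), twist by $|\det|^{(j-i-1)/2}$, which moves one end of $[j-i]$ to $1$.
\end{proof}

The next lemma belongs to the theory of \cite{Sa13}, but has a short direct proof.

\begin{lem}\label{lem: cyclic}
For every $q$, the $\mathbb T_q$-module $C_c(K_q\backslash G/H)$ is generated by the characteristic function $\mathbf 1$ of the trivial double coset.
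\end{lem}

\begin{proof}
The double cosets are the $H$-orbits of self-dual lattices $M\subset V$. By Witt's theorem over $\Z_q$, an orbit is determined by the type $(q^{a_1},\dots,q^{a_k})$ of the form on $M\cap V_1$. If $e$ is the projector onto $V_1$, then $[M:M\cap e^{-1}M]=q^{2|a|}$. Let $W_d$ be the span of the orbits with $|a|\le d$. Its dimension is at most the number of partitions of size $\le d$ with at most $k$ parts.

Let $p_j=\sum_i(b_i^j+b_i^{-j})$ have weight $j$, and let $T$ be a polynomial in $p_1,\dots,p_k$ of weight $\le d$. The Satake isomorphism is triangular, so $T\mathbf 1$ is supported on lattices $M$ for which $M'=M\cap V(\Z_q)$ has index at most $q^d$ in both $M$ and $V(\Z_q)$. The kernel of $e:M'\to V(\Z_q)/M'$ has index at most $q^{2d}$ in $M$ and lies in $e^{-1}M$. Hence $T\mathbf 1\in W_d$. The polynomials $T$ form a space whose dimension is the number of partitions above, so it suffices to show that $T\mathbf 1=0$ implies $T=0$.

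Let $\mathrm{Pf}_i$ be the Pfaffian of $\langle e\,\cdot,\cdot\rangle$ on the $2i$-th step of an isotropic flag, for $i\le k$. It is generically non-zero because $k\le n$. Averaging products of positive powers of the $|\mathrm{Pf}_i|$ over $K_q$ gives positive $H$-invariant Hecke eigenfunctions with
$$
\log_q(b_1,\dots,b_g)=(g,\dots,1)+(c_1,c_1,\dots,c_k,c_k,0,\dots,0)\,,\qquad c_1>\dots>c_k>0\,.
$$
If $T\mathbf 1=0$, then $T$ vanishes at all these points. There $p_j=(q^{j/2}+q^{-j/2})\sum_{i\le k}(v_i^j+v_i^{-j})+\text{const}$, where $(v_1,\dots,v_k)$ ranges over an open subset of $\R^k$. These $k$ functions are algebraically independent, so $T=0$.
\end{proof}

\begin{lem}\label{lem: unique}
Let $\chi\ne1$ be a unitary unramified character. Every $G_2$-invariant linear form on a direct summand of $\Ind_{P_{2k}}^G(\chi\circ\det\otimes1)$ is $H$-invariant.
\end{lem}

\begin{proof}
The representation consists of sections of a line bundle on the variety of isotropic $2k$-planes $I\subset V$. The planes with $I\cap V_2=0$ are the graphs of anti-isometries $V_1\to V_2$, and form one open $G_2$-orbit.

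Suppose that $0\ne v\in I\cap V_2$. Complete $v$ to a hyperbolic pair $(v,v')$ in $V_2$, and consider the element of $G_2$ that acts by $(q,q^{-1})$ on this pair and trivially on its orthogonal complement. It preserves $I$, and $\chi\circ\det$ takes the value $\chi(q)\notin\R_{>0}$ on it. Modulus characters are positive, so the orbit of $I$ carries no invariant distribution. By \cite[Theorem 6.9]{BZ76}, neither does the union of these orbits. The space of $G_2$-invariant forms therefore has dimension at most $1$, and the perfect group $G_1$ acts trivially on it.
\end{proof}

\section{The residual representation}\label{sec: pi}

\subsection{Construction}

Until the end of Section \ref{sec: proof residue}, the pair $(k,n)$ is as in Theorem \ref{thm: residue}, so that $m\ge k$ or $m=0$. Put $s_i=k-i+\frac12$ for $1\le i\le k$.

Choose a cuspidal eigenform of level $1$ and weight $2n+2$. Let $\tau$ be its unitary automorphic representation, and $L(s)$ its finite $L$-function, with centre $\frac12$. We may assume that
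\begin{equation}\label{eqn: L}
L(s_i-m)\ne0\qquad(1\le i\le k)\,.
\end{equation}
For $m\ge k$ this follows from the functional equation, as $-n<s_i-m\le-\frac12$. For $m=0$ the integer $n$ is odd, and we need only $L(\frac12)\ne0$. The product of the discriminant with $E_4^{(n-5)/2}$ is positive on the imaginary axis. Its central value is thus non-zero, and so is that of some eigenform.

By Deligne's bound, $\tau_q$ is induced from $(\chi_q,\chi_q^{-1})$ with $\chi_q$ unitary. We call $q$ \emph{generic} if it is odd and $\chi_q^2\ne1$. Almost all primes are generic, because $\chi_q^2=1$ puts $\sqrt q$ in the coefficient field of the eigenform.

Write $\mathfrak g=\mathfrak k\oplus\pf$ for the complexified Cartan decomposition, with $\pf=\pf^+\oplus\pf^-$ and $\pf^+=\Sym^2\C^g$. Let $x\in\mathfrak k$ be Hermitian with eigenvalues $(1^k,0^m,(-1)^k)$ on $\C^g$. It defines a parabolic subalgebra $\mathfrak q=\mathfrak l\oplus\mathfrak u$ with Levi subgroup $\mathsf L=U(k,k)\times\Sp_{2m}(\R)$. The sum of the roots in $\mathfrak u\cap\pf$ is
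$$
\mu_0=(n+1)\cdot(1^k,0^m,(-1)^k)\,.
$$
For a $K$-type $\mu$, let $\mu(x)$ be the largest eigenvalue of $x$ on it.

\begin{prop}\label{prop: pi}
There is an irreducible $\pi\subset L^2([G])$, unramified at all primes and stable under complex conjugation, with the following properties.
\begin{enumerate}[label=\alph*)]
\item $\pi_q$ is the unramified summand of $\Ind_{P_{2k}}^G(\chi_q\circ\det\otimes1)$, with parameter
$$\chi_q(q)[2k]\cup\chi_q(q)^{-1}[2k]\cup[2m+1]\,.$$
\item The cuspidal components of $\pi$ lie in shuffles of the two sequences
$$
(\tau|\cdot|^{-s_1},\dots,\tau|\cdot|^{-s_k})\qquad\text{and}\qquad(|\cdot|^{-m},\dots,|\cdot|^{-1})\,,
$$
and the component for their concatenation is non-zero.
\item $\pi_\infty$ is the Vogan--Zuckerman module $A_{\mathfrak q}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E(\phi,u)$ be the Eisenstein series induced from the representation $\tau|\cdot|^{u_1}\otimes\dots\otimes\tau|\cdot|^{u_k}\otimes1$ of $\GL_2^k\times\Sp_{2m}$, with $\phi$ unramified at all primes. Embed the trivial representation of $\Sp_{2m}$ in the principal series with exponent $(-m,\dots,-1)$. The cuspidal components of $E(\phi,u)$ are then the $M(w,u)\phi$, where $w$ runs over the signed permutations of the $k+m$ blocks that keep the order and signs of the last $m$. They control the poles of $E(\phi,u)$ \cite[I.4.10, II.1.7]{MW95}.

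At the finite places, the roots inverted by $w$ contribute the factors
$$
\frac{L(u_i\pm u_j,\tau\times\tau)}{L(u_i\pm u_j+1,\tau\times\tau)}\ \ (i<j)\,,\qquad\frac{L(u_i+t)}{L(u_i+t+1)}\ \ (|t|\le m)\,,\qquad\frac{\zeta(2u_i)}{\zeta(2u_i+1)}\,,
$$
where the last one accompanies $t=0$. For fixed $i$, the values of $t$ that occur form an interval $[t_i,m]$, so the middle factors telescope to $L(u_i+t_i)/L(u_i+m+1)$. Near $s=(s_1,\dots,s_k)$ the only poles are therefore simple ones along $u_i-u_{i+1}=1$ and $u_k=\frac12$.

At the real place, the rank one operators with positive argument are holomorphic. The others are attached to representations $\tau_\infty|\cdot|^{v}\times1$ of $\GL_3(\R)$ with $|v|<n+\frac12$. In this range the representation is irreducible \cite{Sp81}, and the two opposite operators compose to a non-zero multiple of $((n+\frac12)^2-v^2)^{-1}$. So these operators are holomorphic isomorphisms. They allow us to sort the exponents $(s_1,\dots,s_k,m,\dots,1)$. Hence, at $u=s$, our induced representation of $G(\R)$ is a quotient of a standard module, and the operator for the longest $w$ maps it onto the Langlands quotient $J$.

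It follows that the limit
$$
\lim_{u\to s}\ (u_k-\tfrac12)\prod_{i<k}(u_i-u_{i+1}-1)\,E(\phi,u)
$$
exists. Only those $w$ that produce all $k$ poles contribute, and they give the shuffles in b). The longest $w$ contributes a non-zero term by \eqref{eqn: L}. All exponents are negative, so the limits are square integrable \cite[I.4.11]{MW95}. They generate a semisimple representation $\pi$, which must be the tensor product of $J$ with the irreducible unramified representations in a). It is stable under conjugation because $\tau$ is and $s$ is real.

Up to a factor $\sqrt{-1}$, the element $x$ is conjugate to the generator of the diagonal $SO(2)\subset\GL_2(\R)^k$. By Frobenius reciprocity, every $K$-type $\mu$ of the standard module satisfies
\begin{equation}\label{eqn: Ktype}
\mu(x)\ge2k(n+1)\,,
\end{equation}
and $\mu_0$ occurs. The inequalities $\|\mu\|^2\ge\mu(x)^2/2k$ and $\sum_{i<j}(\mu_i-\mu_j)\ge n\,\mu(x)$ show that $\mu_0$ is the lowest $K$-type, so it occurs in $J$ \cite{Vo81}. The infinitesimal character of $\tau_\infty|\cdot|^{s_i}$ is $\{g-i+1,-m-i\}$, so $J$ has the infinitesimal character of the trivial representation. An irreducible unitary module with these two properties is $A_{\mathfrak q}$ \cite[Proposition 6.1]{VZ84}.
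\end{proof}

\subsection{Its cohomology}\label{sec: VZ}

For a $(\mathfrak g,K)$-module $M$, let $C(M)=\Hom_K(\wedge\pf,M)$ be the relative Lie algebra complex. Its differential vanishes if $M$ is unitary with zero Casimir. By \cite[Section 3]{VZ84}, the only $K$-type common to $\pi_\infty$ and $\wedge\pf$ is $\mu_0$, it occurs once in $\pi_\infty$, and
$$
C(\pi_\infty)\cong\Hom_{\mathsf L\cap K}(\wedge(\mathfrak l\cap\pf),\C)=H^*(Y)\,,\qquad Y=\Gr(k,2k)\times\LG_m\,.
$$
Explicitly, the cochain $\omega_\epsilon$ attached to $\epsilon\in H^*(Y)$ has coefficient $\mathrm{vol}_{\mathfrak u\cap\pf}\wedge\epsilon$ along the highest weight vector of $\mu_0$. If $C(\pi_\infty^\vee)$ is described in the same way using $-x$, then by Schur's lemma the pairing between the two complexes is a non-zero multiple of the Poincar\'e pairing on $Y$.

\section{The period over \texorpdfstring{$\Sp_{2k}\times\Sp_{2n}$}{Sp(2k) x Sp(2n)}}\label{sec: period}

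Fix distinct generic primes $p$ and $q$, and put
$$
z=D_p(p^{m+1})\ \text{ if }m\ge k\,,\qquad z=D_p(p)\,D_p'(1)\ \text{ if }m=0\,.
$$
By Proposition \ref{prop: pi} a), $z$ acts on $\pi$ by a non-zero scalar $z(\pi)$.

On a Siegel set of $G$ we write the torus coordinates as $t_i=R_iR_{i+1}\cdots R_g$, with the $R_r$ bounded below. The Haar measure is comparable to $\delta^{-1}\prod d^\times R_r$, where $\delta=\prod R_r^{r(2g-r+1)}$.

\subsection{Square integrability}

For $\phi\in C_c^\infty(K_p\backslash G(\A))$ and $b\in[G_1]$, define functions on $[G]$ by
$$
F_{\phi,b}(y)=\int_{[G_2]}\sum_{\gamma\in G(\Q)}\phi(y^{-1}\gamma bh)\,dh\,,\qquad F_\phi=\int_{[G_1]}F_{\phi,b}\,db\,.
$$
Thus $F_\phi$ is the smoothing by $\phi$ of the invariant measure $\mu_H$ on $[H]\subset[G]$.

\begin{prop}\label{prop: L2}
The function $y\mapsto\int_{[G_1]}|zF_{\phi,b}(y)|\,db$ lies in $L^2([G])$.
\end{prop}

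\begin{proof}
Let $R=\max R_r$ be large. Fix a small $\varepsilon>0$ and a subset $\Sigma\subset\{1,\dots,g\}$, and consider the region where $R_r\ge R^\varepsilon$ exactly for $r\in\Sigma$. We use the standard bound
\begin{equation}\label{eqn: kernel}
\sum_\gamma|\phi(y^{-1}\gamma h)|\ll\delta\qquad\text{uniformly in }h\in G(\A)\,,
\end{equation}
which also holds for $z\phi$ and all its derivatives.

Suppose that $\gamma$ contributes to $zF_{\phi,b}(y)$, and let $e$ be the orthogonal projector onto $U=\gamma V_1$. Then $y^{-1}ey$ lies in a fixed compact set. So $e$ has bounded denominators, and its matrix entries from $I_r$ to $V/I_r$ are $O(R_r^{-1})$. For $r\in\Sigma$ these entries vanish, and
$$
I_r=(I_r\cap U)\oplus(I_r\cap U^\perp)\,,\qquad i_r:=\dim I_r\cap U\,,\quad j_r:=r-i_r\,.
$$
We treat separately the partial sum $F^{\mathbf i}_b$ of $F_{\phi,b}$ over all $\gamma$ with such a splitting and a given $\mathbf i=(i_r)_{r\in\Sigma}$. It is left invariant under $\bigcap_{r\in\Sigma}P_r(\Q)$.

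\emph{Case 1: $0\le j_r-i_r\le2m$ for all $r\in\Sigma$.} If $bh\in[H]$ contributes, the lattices defined by $y$ and $bh$ have comparable successive minima. Up to bounded factors, the torus coordinates of $b$ and $h$ are therefore complementary subsequences of $(t_1,\dots,t_g)$. For each $r$, let $i_r$ and $j_r$ count their members among the first $r$. For $r\in\Sigma$ this agrees with the previous notation. For a given pair of subsequences, the set of such $bh$ has measure $\ll\prod_rR_r^{-i_r(2k-i_r+1)-j_r(2n-j_r+1)}$. By \eqref{eqn: kernel}, the quantity $\delta^{-1}(\int|zF_b^{\mathbf i}|\,db)^2$ is bounded by a finite sum of terms $\prod_r R_r^{-e_r}$, where, for $(i,j)=(i_r,j_r)$,
$$
e_r=2i(2k-i+1)+2j(2n-j+1)-r(2g-r+1)=(j-i)(2m+1-j+i)+2i\,.
$$
We have $e_r\ge2$ for $r\in\Sigma$. Each term is thus $\ll R^{-2+O(\varepsilon)}$, which is integrable.

\emph{Case 2: $j-i<0$ or $j-i>2m$, where $(i,j)=(i_r,j_r)$ for some $r\in\Sigma$.} We claim that the constant term of $zF_b^{\mathbf i}$ along $N_r$ vanishes. The constant term of $F_b^{\mathbf i}$ is a sum of orbital integrals over the spaces $N_r/(N_r\cap\Sp(U^\perp))$. Consider the factor at $p$ of one of them, divided by $|\det|^{(2g-r+1)/2}$, as a function on $\GL_r\times\Sp_{2g-2r}$. A change of variables shows that it is left invariant under $\Sp_{2n-2j}$, and transforms under $\GL_j$ by
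$$
|\det|^{(2g-r+1)/2-(2n-j+1)}=|\det|^{(j-i-2m-1)/2}\,.
$$
If $j<i$, then $(n-j)-(k-i)\ge m+1$, and Lemma \ref{lem: kill} a) for $\Sp_{2g-2r}$ shows that $D_p(p^{m+1})$ kills it. If $j-i>2m$, then $m=0$, since otherwise $j\le n\le2m$. In that case $D_p'(1)$ kills it by Lemma \ref{lem: kill} b). This proves the claim.

For any measurable function $c$ on $[G_1]$ with $|c|\le1$, all derivatives of $\int c(b)\,zF_b^{\mathbf i}\,db$ are $\ll\delta$, uniformly in $c$. As its constant term along $N_r$ vanishes, this function is $\ll_N\delta R_r^{-N}$ for every $N$, uniformly in $c$ \cite[I.2.10]{MW95}. Taking the supremum over $c$, we see that $\int|zF_b^{\mathbf i}|\,db$ decreases rapidly in our region.
\end{proof}

By the closed graph theorem, $z\mu_H$ is therefore a distribution vector of $L^2(G(\Z)\backslash G(\R))$. Pairing with it defines a continuous $H(\R)$-invariant linear form $\ell$ on the smooth vectors of $\pi_\infty$.

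\subsection{Non-vanishing}

\begin{prop}\label{prop: nonzero}
The linear form $\ell$ is non-zero.
\end{prop}

\begin{proof}
Let $O=O(2k,2k)$ be split. The Weil representation of $G\times O$ acts on $\Sc=\Sc(V(\A)^{2k})$, and $\Sc'=z\Sc^{K_p}$ is stable under $O(\A)$. For $\varphi\in\Sc'$ and $K$-finite $\eta\in\pi$, put
$$
\theta_\varphi(y)=\sum_{v\in V(\Q)^{2k}}\varphi(y^{-1}v)\,,\qquad\Theta(\varphi,\eta)=\int_{[G]}\theta_\varphi\,\eta\,.
$$

\emph{Step 1: convergence.} Let $m\ge k$. We have $\theta_{|\varphi|}\ll\prod R_r^{2kr}$. In each shuffle of Proposition \ref{prop: pi} b), count the exponents of the $\GL_2$ blocks twice. The first $r$ exponents then have sum at most $-rk/2$. By \cite[I.4.1]{MW95}, $|\eta|\ll\delta^{1/2}\prod R_r^{-rk/2}$ up to logarithms. The exponent of $R_r$ in $\theta_{|\varphi|}|\eta|\delta^{-1}$ is thus at most $r(r-2m-1-k)/2$, which is negative as $r\le2k+m$.

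Let $m=0$. The factor $D'_p(1)$ of $z$ implies that, at the place $p$,
\begin{equation}\label{eqn: mean zero}
\int_{I^{2k}}\varphi(v+u)\,du=0\qquad\text{for all lines }I\subset V(\Q_p)\text{ and }v\in(I^\perp)^{2k}\,.
\end{equation}
Indeed, since $2k=g$, these integrals define a vector in a representation induced from $P_1$ with trivial $\GL_1$-character. Poisson summation along $I_1^{2k}$ now shows that $\theta_\varphi$ decreases rapidly.

In both cases $\Theta$ is continuous in $\varphi$. The function $h\mapsto\Theta(h\varphi,\eta)$ lives on $[O]$. Its Fourier coefficients along the Siegel unipotent radical $N'\subset O$ are indexed by alternating matrices $B$. At $h=1$ they are the integrals $\Theta_B(\varphi,\eta)$ obtained by summing only over the $v$ with Gram matrix $B$.

\emph{Step 2: $\Theta_0\ne0$.} Take $\eta$ of level $1$, and $\varphi=\varphi_\infty\otimes z\mathbf 1_{V(\widehat\Z)^{2k}}$ with $\varphi_\infty$ compactly supported on linearly independent tuples. For $a\in\GL_{2k}(\A)$ and $y_0\in K$, let
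$$
\xi(a,y_0)=|\det a|^{-n-1/2}\int_{[\Sp_{2m}]}\eta_{P_{2k}}(ahy_0)\,dh\,,
$$
where $\eta_{P_{2k}}$ is the constant term. The integrand is square integrable, and its components whose cuspidal support on $\Sp_{2m}$ involves $\tau$ are orthogonal to the constants. So the only cuspidal component of $\xi$ lies in $\tau|\cdot|^{-s_1}\otimes\dots\otimes\tau|\cdot|^{-s_k}$. Hence $\xi$ is a Hecke eigenform with the corresponding eigenvalues, and it is non-zero for some $\eta$.

Let $v_0$ be a basis of $I_{2k}$, and put $\Phi(y)=\sum_{A\in\GL_{2k}(\Q)}\varphi(y^{-1}v_0A)$. Unfolding gives $\Theta_0(\varphi,\eta)=Z(0)$, where
$$
Z(s)=\int_K\int_{[\GL_{2k}]}\Phi(ay_0)\,\xi(a,y_0)\,|\det a|^{-s-n-1/2}\,da\,dy_0\,.
$$
For $m\ge k$ the unfolding is justified by Step 1. For $m=0$ it is justified because $\Phi$ decreases rapidly on $[\GL_g]$: it vanishes when $t_g$ is small, and is $\ll t_1^{-N}$ by \eqref{eqn: mean zero} and Poisson summation. In both cases $|\det a|$ is bounded below on the support, so $Z(s)$ converges for $\operatorname{Re}s\ge0$. For large $\operatorname{Re}s$, the unramified calculation of \cite{GJ72} gives
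$$
Z(s)=z(s)\,Z_\infty(s)\prod_{i=1}^kL(s+m+1+s_i)\,.
$$
Here $z(s)$ is entire with $z(0)=z(\pi)$, and the real zeta integral $Z_\infty$ is entire. The identity persists at $s=0$, where the Euler products converge. We can choose $\varphi_\infty$ with $Z_\infty(0)\ne0$, so $\Theta_0\ne0$.

\emph{Step 3: $\Theta_B\ne0$ for some invertible $B$.} By Step 2, the functions $h\mapsto\Theta(h\varphi,\eta)$ span a non-zero $O(\Q_q)$-module $W$. By unramified Howe duality \cite{MVW87,Ra82}, every non-zero quotient of the full theta lift of $\pi_q$ surjects onto the unramified representation with parameter $\chi_q(q)[2k]\cup\chi_q(q)^{-1}[2k]$. This representation is therefore a subquotient of $W$. It is induced from the character $\chi_q\circ\det$ of the Siegel parabolic, because this unitary induction is irreducible for $\chi_q^2\ne1$ by Bruhat's criterion. In particular it contains $C_c^\infty(N'(\Q_q))$, as the sections supported on the open cell.

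Let $0\ne f\in C_c^\infty(N'(\Q_q))$ have Fourier transform supported on invertible matrices. By what we have just seen, $fW\ne0$. But if $\Theta_B=0$ for all invertible $B$, the functions in $fW$ vanish at every $h$ with $h_q=1$. They then vanish everywhere by weak approximation, a contradiction.

\emph{Step 4: conclusion.} Acting by $\GL_{2k}(\Q)$, we may take $B$ to be the Gram matrix of $V_1$, so that the tuples $v$ form the orbit $G/G_2$. By continuity we may take $\varphi$ compactly supported. Thus, for some $\phi$ and $\eta$, the continuous function
$$
b\mapsto\int_{[G]}zF_{\phi,b}\cdot\eta
$$
on $[G_1]$ is non-zero at $b=1$. As a function of the data at $q$, the integral is an invariant pairing between $C_c^\infty(G/G_2)$ and $\pi_q$, that is, a $G_2$-invariant form on $\pi_q$. By Lemma \ref{lem: unique} our function is invariant under $G_1(\Q_q)$, so it is constant by strong approximation. Proposition \ref{prop: L2} and Fubini's theorem give $\int zF_\phi\cdot\eta\ne0$.

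Averaging over $K_p$ and translating at the other primes, we may assume that $\eta$ has level $1$, and then that $\phi$ is left $G(\widehat\Z)$-invariant. By Lemma \ref{lem: cyclic}, we may further assume that the finite part of $\phi$ is the characteristic function of $G(\widehat\Z)$. The integral is then a value of $\ell$.
\end{proof}

\subsection{The real place}

See \cite{Su19} for related results on cohomological test vectors.

\begin{lem}\label{lem: test}
The restriction of $\ell$ to the $K$-type $\mu_0$ is non-zero.
\end{lem}

\begin{proof}
Let $v_1$ be a basis of $V_1$. The formula
$$
\langle\varphi,\eta\rangle=\int_{G_2(\R)\backslash G(\R)}\varphi(y^{-1}v_1)\,\ell(y\eta)\,dy
$$
defines a non-zero invariant pairing on $\Sc(V(\R)^{2k})\times\pi_\infty$. It converges because the orbit of $v_1$ is closed and $\ell(y\eta)$ has moderate growth on it.

In the Fock model $\mathcal F^+\otimes\mathcal F^-$, the degree of a $K$-type $\mu$ is $\sum|\mu_i|$. By \eqref{eqn: Ktype}, $\mu_0$ has minimal degree in $\pi_\infty$. By \cite[Lemma 4.1]{Ho89}, the joint harmonics of type $\mu_0$ therefore generate the maximal $\pi_\infty^\vee$-isotypic quotient of the Fock model, under the action of both members of the dual pair.

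The $(n+1)$-st power of a $k\times k$ minor in isotropic coordinates is harmonic. It generates in $\mathcal F^+$ a $K$-type $((g+1)^k,k^n)$ killed by $\pf^-$. This $K$-type occurs in $\wedge^d\pf^+$ for $d=kn+\binom{k+1}2$, so it defines a cochain $\varphi^+\in C^d(\mathcal F^+)$. The module it generates is unitary with zero Casimir, so $\varphi^+$ is closed. Let $\varphi^-\in C^d(\mathcal F^-)$ be its conjugate. The values of $\varphi^+\wedge\varphi^-$ span the tensor product of the two $K$-types, whose Cartan component consists of joint harmonics of type $\mu_0$. Acting by the enveloping algebra and the maximal compact subgroup of $O(\R)$, we obtain closed cochains
$$
\varphi\in C^{2d}(\mathcal F^+\otimes\mathcal F^-)\,,\qquad\omega\in C^{n(n+1)}(\pi_\infty)\qquad\text{with}\quad\langle\varphi\wedge\omega\rangle\ne0\,.
$$

Let $\Gamma\subset G_2(\R)$ be a cocompact torsion-free lattice. Up to a non-zero constant, $\langle\varphi\wedge\omega\rangle$ is the integral over $\Gamma\backslash\Hc_g$ of the product of the closed forms $\varphi(y^{-1}v_1)$ and $\ell(y\omega)$. In terms of the distance to $\Gamma\backslash\Hc_n$, the first decays faster than any exponential and the second grows at most exponentially. Suppose that $\ell$ vanishes on $\mu_0$. Then the second form vanishes along $\Hc_n$, and geodesic retraction onto $\Hc_n$ gives it a primitive of at most exponential growth. By Stokes' theorem the integral is zero, a contradiction.
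\end{proof}

\section{Residual classes in cohomology}\label{sec: coh}

\subsection{Hodge types}\label{sec: types}

The representation $\wedge\pf^+=\wedge\Sym^2\C^g$ is a multiplicity-free sum of $K$-types $V_\kappa$, indexed by partitions $\kappa$.

\begin{defn}
We call $\kappa$ \emph{bad} if $\kappa_1\ge g+1$ or $\kappa_{k+1}\ge n+1$, and \emph{good} otherwise. We put
$$
C^\flat(M)=\bigoplus_{\kappa\text{ good}}\Hom_K(V_\kappa\otimes\wedge\pf^-,M)\,.
$$
\end{defn}

Adding boxes to a bad partition keeps it bad. By Pieri's rule the bad types span an ideal of the exterior algebra, so $C^\flat(M)$ is a quotient complex of $C(M)$. It is an exact functor of $M$. Filtering by holomorphic degree, its graded pieces are the displayed summands with the differential $\overline\partial$.

The largest eigenvalue of $x$ on each of $\wedge\pf^\pm$ is $k(n+1)$. So if the $K$-types of $M$ satisfy \eqref{eqn: Ktype}, only those $V_\kappa$ contribute that meet $\wedge^{\mathrm{top}}(\mathfrak u\cap\pf^+)\otimes\wedge(\mathfrak l\cap\pf^+)$. As $\mathfrak l\cap\pf^+=(\C^k\otimes\C^k)\oplus\Sym^2\C^m$, these have the form
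\begin{equation}\label{eqn: kappa}
\kappa=(n+1+\nu_1,\dots,n+1+\nu_k,\ k+\rho_1,\dots,k+\rho_m,\ \nu'_1,\dots,\nu'_k)\,.
\end{equation}
Here $\nu$ is a partition inside the $k\times k$ square, $\nu'$ is its transpose, and $\rho$ is a highest weight of $\wedge\Sym^2\C^m$.

For $M=\pi_\infty$, the summand \eqref{eqn: kappa} is the line in $H^*(Y)$ spanned by the Schubert class $\sigma_\nu\otimes\sigma_\rho$ \cite{Ko63}. It is bad exactly when $\nu_1=k$ or $\rho_1=m+1$. Therefore
\begin{equation}\label{eqn: flat}
C^\flat(\pi_\infty)=H^*(\Gr(k,2k))/(\sigma_{(k)})\otimes H^*(\LG_m)/(\lambda_m)\,,
\end{equation}
where the second factor is omitted if $m=0$.

\begin{lem}\label{lem: acyclic}
Let $M$ be induced from $P_r(\R)$, from a module on which $\mathfrak{gl}_r$ has generalized infinitesimal character $S$. If the $\overline\partial$-complex $\Hom_K(V_\kappa\otimes\wedge\pf^-,M)$ is not acyclic, then $S\subset\{\kappa_1-1,\dots,\kappa_g-g\}$.
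\end{lem}

\begin{proof}
Let $W$ be the inducing module twisted by $|\det|^{(2g-r+1)/2}$. Put $\mathfrak P=\mathfrak k\oplus\pf^-$ and $\mathfrak r=\mathfrak P\cap\operatorname{Lie}(P_r)_\C$. The complex computes $H^*(\mathfrak P,K;V_\kappa^\vee\otimes M)$. Since $\mathfrak P=\mathfrak k+\mathfrak r$, evaluation at the identity and Frobenius reciprocity identify this with $H^*(\mathfrak r,K\cap P_r;V_\kappa^\vee\otimes W)$.

The algebra $\mathfrak P$ is the stabilizer of a Lagrangian $F\subset V_\C$ without real vectors, and $V_\kappa$ is the Schur functor of $E=V_\C/F$. Thus $I_r$ embeds in $E$, and $\mathfrak r=(\mathfrak{gl}_r\oplus\mathfrak P')\ltimes\mathfrak v$. Here $\mathfrak P'$ is the analogue of $\mathfrak P$ in genus $g-r$, and $\mathfrak v\cong\Hom(E/I_r,I_r)$ acts trivially on $W$. By Kostant's theorem, the infinitesimal characters of $\mathfrak{gl}_r$ on $H_*(\mathfrak v,V_\kappa)$ are subsets of $\{\kappa_i-i+(2g-r+1)/2\}$. The Hochschild--Serre spectral sequence and Wigner's lemma show that the cohomology vanishes unless one of them is the infinitesimal character of $W$.
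\end{proof}

\subsection{Franke's filtration}

Let $\mathbf H^*$ be the direct limit of the complex cohomology of $\Ac_g$ over all levels. Let $\mathscr A$ be the space of automorphic forms on $[G]$ with the generalized infinitesimal character of the trivial representation. We use the following results.
\begin{itemize}
\item $\mathbf H^*=H^*(C(\mathscr A))$ \cite[Theorem 18]{Fr98}.
\item The forms with the cuspidal support of $\pi$ make up a direct summand $\mathscr A_\pi$ of $\mathscr A$, spanned by Laurent coefficients of Eisenstein series \cite{FS98}. In particular its $K$-types satisfy \eqref{eqn: Ktype}.
\item Let $\mathscr A^2_\pi\subset\mathscr A_\pi$ be the square integrable part. Then $\mathscr A_\pi/\mathscr A_\pi^2$ has a finite filtration by sums of modules induced from proper parabolic subgroups, from
\begin{equation}\label{eqn: piece}
\Pi_1|\det|^{c_1}\otimes\dots\otimes\Pi_h|\det|^{c_h}\otimes\Pi_0\otimes\C[\log|\det|_1,\dots,\log|\det|_h]\,.
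\end{equation}
Here the $\Pi_i$ are unitary discrete automorphic representations of the Levi factors, $\Pi_0$ belongs to the symplectic factor, $\operatorname{Re}c_i\ge0$, and the total cuspidal support is that of $\pi$. See \cite[Theorem 14]{Fr98} and \cite{Gr13}.
\end{itemize}

\begin{prop}\label{prop: quasi}
The inclusion $C^\flat(\mathscr A^2_\pi)\to C^\flat(\mathscr A_\pi)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Let $M$ be induced from \eqref{eqn: piece}. We show that $C^\flat(M)$ is acyclic. Up to the signs of the exponents, the factors $\tau|\cdot|^{s_1},\dots,\tau|\cdot|^{s_k},|\cdot|^m,\dots,|\cdot|^1$ are distributed among the $\Pi_i$.

The parameter of a unitary unramified representation of a symplectic group is a union of segments $a[d]$ with $q^{-1}<|a|<q$, by the classification in \cite{MT11}. Apply this to $\Pi_0$ at an unramified prime. If its support contains an exponent $t>1$, then it also contains $t-1$. Since the parabolic is proper, it follows that the general linear factors contain $\tau|\cdot|^{\pm s_1}$, or that $m>0$ and they contain $|\cdot|^{\pm m}$.

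By \cite{MW89}, the support of $\Pi_i|\det|^{c_i}$ is a segment with non-negative centre. If it contained a negative exponent $-t\in\frac12\Z$, it would also contain $t$, whereas our exponents have distinct absolute values. So the signs above are positive. Inducing in stages, $M$ is as in Lemma \ref{lem: acyclic}, with $g\in S$ or $0<m\in S$.

Suppose that the summand of type $\kappa$ is not acyclic. Then $\kappa$ has the form \eqref{eqn: kappa}. If $\kappa_i-i=g$ for some $i$, then $\kappa_1\ge g+1$. If $\kappa_i-i=m$, then $i>k$ by \eqref{eqn: kappa}, so $\kappa_{k+1}\ge n+1$. In either case $\kappa$ is bad.
\end{proof}

The differential of $C^\flat(\mathscr A_\pi^2)$ is zero. Composing with the orthogonal projection onto $\pi=\pi_\infty\otimes\pi_f$, we obtain a $G(\A_f)$-equivariant map
$$
\Res:\mathbf H^*\longrightarrow H^*(C^\flat(\mathscr A_\pi))=C^\flat(\mathscr A^2_\pi)\longrightarrow C^\flat(\pi_\infty)\otimes\pi_f\,.
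$$
It sends the class of a square integrable harmonic form to the good part of its $\pi$-component. It kills tautological classes, because they are $G(\A_f)$-invariant. At level $1$ we regard it as a map $H^*(\Ac_g,\C)\to C^\flat(\pi_\infty)$.

\section{Residues of product cycles}\label{sec: proofs}

\subsection{Tautological factors}

Let $\mathsf j:\LG_k\times\LG_m\to Y$ be the natural inclusion. The map $\mathsf j^*$ is surjective, and sends both $\sigma_{(k)}$ and $\sigma_{(1^k)}$ to $\pm\lambda_k$. By \eqref{eqn: flat} and the projection formula, pushforward induces a map
$$
\mathsf j_*:\Rt^*(\Ac_k)\otimes\Rt^*(\Ac_m)\otimes\C\longrightarrow C^\flat(\pi_\infty)\,.
$$

\begin{prop}\label{prop: formula}
The map $\mathsf j_*$ is injective. There is a constant $c\ne0$ such that $\Res(\alpha\times\beta)=c\cdot\mathsf j_*\Delta^*(\alpha\otimes\beta)$ for all tautological $\alpha$ and $\beta$.
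\end{prop}

\begin{proof}
Suppose that $\mathsf j_*y\in(\sigma_{(k)},\lambda_m)$. As $\sigma_{(k)}\sigma_{(1^k)}=0$ and $\lambda_m^2=0$, we have $\int y\,\lambda_k\lambda_m\,\mathsf j^*\epsilon=0$ for all $\epsilon\in H^*(Y)$, where $\lambda_m$ is omitted if $m=0$. The $\lambda_k$- and $\lambda_m$-pairings on the tautological rings are perfect, so $y=0$.

Represent $\alpha$ and $\beta$ by invariant forms. Then $z(\alpha\times\beta)$ is represented by a closed current, whose coefficients are $K$-finite distribution vectors of $L^2$ built from $z\mu_H$. Such a current is cohomologous to its harmonic projection. Indeed, a negative power of $1+\square$, where $\square$ is the Laplacian, turns it into a cohomologous $L^2$ form, to which the Kodaira--de Rham decomposition applies. Harmonic $L^2$ forms are automorphic \cite{BG83}. So $z(\pi)\Res(\alpha\times\beta)$ is the good part of the $\pi$-component of this current. That component pairs with a cochain $\omega_\epsilon$ to give the top degree part of
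\begin{equation}\label{eqn: pairing}
\ell(\omega_\epsilon)|_{\pf_H}\wedge\alpha\wedge\beta\,,\qquad\pf_H=\pf\cap\operatorname{Lie}(H)_\C\,.
\end{equation}

Choose $x$ to be $\sqrt{-1}$ times the generator of the simultaneous rotation in the planes spanned by the coordinates $i$ and $k+i$, for $i\le k$. The involution $\iota$ of $G$ with fixed group $H$ sends $x$ to $-x$. Hence
$$
\pf_H=(\mathfrak l\cap\pf_H)\oplus\{X+\iota X:X\in\mathfrak u\cap\pf\}\,.
$$
Moreover $\mathsf L\cap H=\Sp_{2k}\times\Sp_{2m}$, and its inclusions into $H$ and $\mathsf L$ induce $\Delta$ and $\mathsf j$ on compact duals. If we replace $\ell$ in \eqref{eqn: pairing} by the coefficient along the highest weight vector, Section \ref{sec: VZ} shows that the result is a fixed non-zero multiple of
$$
\int_{\LG_k\times\LG_m}\mathsf j^*\epsilon\cdot\Delta^*(\alpha\otimes\beta)=\int_Y\epsilon\cdot\mathsf j_*\Delta^*(\alpha\otimes\beta)\,.
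$$
The same holds with $-x$ in place of $x$.

Averaging the highest weight coefficient over $K\cap H$ does not change this expression. So the average is a non-zero $K\cap H$-invariant form on $\mu_0$. Such a form is unique up to scalar, because $(U(g),U(k)\times U(n))$ is a Gelfand pair. By Lemma \ref{lem: test}, $\ell|_{\mu_0}$ is a non-zero multiple of it. Poincar\'e duality on $Y$ gives the formula.
\end{proof}

\subsection{Arbitrary cycles}\label{sec: proof residue}

\begin{proof}[Proof of Theorem \ref{thm: residue}]
Define $\res$ as $\Res$ followed by a left inverse of $c\cdot\mathsf j_*$. By Proposition \ref{prop: formula}, it remains to prove that $\Res(\alpha\times\beta)=\Res(\taut(\alpha)\times\beta)$.

Fix a linear form on $C^\flat(\pi_\infty)$. By Poincar\'e duality, the transpose of $\Res$ gives an equivariant map from $\pi_f^\vee$ to the compactly supported cohomology of the tower over $\Ac_g$. Pull back along the proper product maps, multiply by $\beta$ and integrate over the second factor. The result is a map from $\pi_f^\vee$ to the compactly supported cohomology of the tower over $\Ac_k$, which is $G_2(\A_f)$-invariant and $G_1(\A_f)$-equivariant. By Lemma \ref{lem: unique}, its image is fixed by $G_1(\Q_q)$. Hence, for every Hecke operator $T$ on $\Ac_k$ at the prime $q$,
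\begin{equation}\label{eqn: invariance}
\Res(T\alpha\times\beta)=\deg(T)\cdot\Res(\alpha\times\beta)\,.
\end{equation}

The class of $\alpha$ lifts to the intersection cohomology of the Satake compactification \cite[Lemma 2]{Du95}. So it is represented by a harmonic $L^2$ form \cite{Lo88,SS90}. These forms make up a finite-dimensional semisimple Hecke module. By strong approximation, its eigenspace for the degree character at $q$ consists of invariant forms, whose classes are tautological. There is thus a $T$ of degree $1$, with complex coefficients, such that $T\alpha$ is tautological in cohomology.

The map $\taut$ depends only on the cohomology class, since $\lambda_k$ vanishes on the boundary of $\overline\Ac_k$ \cite[Theorem 3]{CMOP24}. It commutes with Hecke operators by the projection formula, as in \cite[Section 4]{IL24}. Therefore $T\alpha=\taut(T\alpha)=\taut(\alpha)$ in cohomology, and \eqref{eqn: invariance} finishes the proof.
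\end{proof}

\subsection{Non-tautological classes}

\begin{proof}[Proof of Theorem \ref{thm: main}]
If $n\ge2k$ or $n=k$, then $\res(\alpha\times[\Ac_n])=\taut(\alpha)\otimes1\ne0$, and we are done.

In the remaining cases $n$ is odd and $j=n-k>0$. Let $\zeta$ generate the socle of $\Rt^*(\Ac_j)$. The product map extends to toroidal compactifications, compatibly with Hodge bundles \cite[Section 2.3]{IL24}. Since $\zeta\lambda_j$ has top degree, every polynomial $\Lambda$ in the $\lambda$ classes satisfies
$$
\int_{\overline\Ac_n}\overline{\zeta\times\alpha}\cdot\Lambda\cdot\lambda_n=\int_{\overline\Ac_j}\zeta\lambda_j\cdot\int_{\overline\Ac_k}\overline\alpha\cdot\Lambda\cdot\lambda_k\,.
$$
So $\taut(\zeta\times\alpha)\ne0$. The pair $(n,n)$ is admissible, and its residue map is non-zero on
$$
Z=\zeta\times\alpha\times[\Ac_n]\in H^*(\Ac_{2n})\,.
$$
The operator $D_p(p)$ acts by a non-zero scalar on the corresponding representation $\pi$. Hence $D_p(p)Z\ne0$.

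Suppose that $\alpha\times[\Ac_n]$ equals a tautological class $\beta$ in cohomology, so that $Z=\zeta\times\beta$. Pushing forward the invariant form $\zeta\otimes\beta$ from the translates of $\Hc_j\times\Hc_{k+n}$ defines a $\mathbb T_p$-linear map
$$
C_c\big(K_p\backslash\Sp_{4n}(\Q_p)/(\Sp_{2j}\times\Sp_{2(k+n)})(\Q_p)\big)\longrightarrow H^*(\Ac_{2n},\C)\,,\qquad\mathbf 1\mapsto Z\,.
$$
As $(k+n)-j=2k\ge1$, Lemma \ref{lem: kill} a) shows that $D_p(p)$ kills the source. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: products}]
The pair $(k,n)=(g-g_l,g_l)$ is admissible. Let $\alpha=[\Ac_{g_1}\times\dots\times\Ac_{g_{l-1}}]$. Its $\lambda_k$-pairing with the appropriate power of $\lambda_1$ is a multinomial coefficient times $\prod_{i<l}\int_{\overline\Ac_{g_i}}\lambda_1^{\binom{g_i}2}\lambda_{g_i}$, which is non-zero \cite{vdG99}. So $\taut(\alpha)\ne0$, and Theorem \ref{thm: main} applies over $\C$.

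Product cycles and $\lambda$ classes are defined over $\Z$. By the smooth compactifications of \cite{FC90}, the rational \'etale cohomology of $\Ac_g$, with coefficients at a prime different from the characteristic, is independent of the algebraically closed field, compatibly with these classes. The statement in cohomology, and hence in the Chow ring, therefore holds over every such field.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: dimension}]
Apply Theorem \ref{thm: residue} to $(1,g-1)$. The residues of the classes $[\Ac_1]\times\beta$ span $\Rt^*(\Ac_{g-2})$, which has dimension $2^{g-3}$.
\end{proof}

\end{document}
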